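# No space-time chaos, and a Poincaré–Bendixson theorem, for scalar parabolic equations on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study all bounded solutions of $u_t=u_{xx}+g(x,t,u,u_x)$ on the real line. The $\varepsilon$-entropy of the attractor in a space-time square of side $R$ is $O(R^{3/2})$, so no such equation has space-time chaos. For periodic $g$ we prove Slijepčević's ergodic Poincaré–Bendixson theorem without his non-degeneracy hypothesis. For autonomous $g$ we classify the invariant measures. In particular, if $g=g(u,u_x)$, every bounded solution is locally close to a periodic travelling wave outside a set of zero space-time density. The main tool is a propagation-of-smallness inequality with optimal dependence on bounded real coefficients. It also gives a parabolic Landis theorem and the sharp exponent for null controllability of semilinear heat equations in one dimension.

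## 1. Results

Consider
$$u_t=u_{xx}+g(x,t,u,u_x),\qquad x\in\mathbb R. \tag{1}$$
All functions are real. Fix $M$ and $K$. Assume that for $|u|,|p|\le M$ the function $g(x,t,u,p)$ is measurable, bounded by $K$, and $K$-Lipschitz in $(u,p)$. Solutions belong to $W^{2,1}_{q,\rm loc}$ for all $q<\infty$.

The *attractor* $\mathcal A$ is the set of solutions on $\mathbb R^2$ with $|u|,|u_x|\le M$. We write $z=(x,t)$ and $\pi u=(u,u_x)$. The set $\mathcal A$ is compact for locally uniform convergence of $\pi u$.

We call $g$ *periodic* if it is invariant under a closed group $\Gamma$ of translations of $\mathbb R^2$ containing a rank-two lattice. Following [S2], the *ergodic attractor* $\mathcal E$ is then the union of the supports of the $\Gamma$-invariant probability measures on $\mathcal A$. It is closed, as one sees by taking countable convex combinations.

### What was known

On the circle, autonomous equations satisfy the Poincaré–Bendixson theorem of Fiedler and Mallet-Paret [FM]. For $g=g(u,u_x)$ the periodic orbits are rotating waves [AF]. See [CZZ] for recent results on invariant measures there. Time-periodic equations on the circle can be chaotic [FS].

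On the line, Collet and Eckmann [CE] introduced the topological entropy per unit length. Their method bounds the entropy of an $R\times R$ square by $O(R^2)$. This order is attained, and one speaks of *space-time chaos*, for equations of Swift–Hohenberg and Ginzburg–Landau type [MZ, TZ]. For formally gradient equations, invariant measures live on equilibria [GS] and the entropy per unit length is zero [Z].

For general periodic $g$, Slijepčević [S2, Theorem 2.2] proved that $\mathcal E$ embeds in the plane, *assuming* that intersections between its elements have finite density. Removing this non-degeneracy hypothesis is the first open problem of [S2, §14]. Under the same hypothesis, [S1] gives zero space-time entropy for autonomous $g$. For time-periodic $g$ it only identifies the entropy with that of a pair of commuting planar homeomorphisms.

### What is new

Let $N_\varepsilon(R)$ be the least number of sets of diameter at most $\varepsilon$ in $C([0,R]^2)$ needed to cover $\mathcal A$.

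**Theorem 1 (no space-time chaos).** *For every $g$ as above, periodic or not, and all $R\ge1$,*
$$\log N_\varepsilon(R)\le C(K)\,R^{3/2}+C(K,M,\varepsilon)\,R .$$

The bound holds equally for translated squares. Tiling long rectangles by squares shows that the topological entropy per unit length is always zero.

**Theorem 2 (unconditional planar embedding).**

*(a) If $u\ne v$ belong to $\mathcal A$ and $t\in\mathbb R$, then $(u-v)(\cdot,t)$ has at most $C(K)\ell$ zeros in $[-\ell,\ell]$ for all large $\ell$. Thus the ergodic attractor is always non-degenerate in the sense of [S2].*

*(b) If $g$ is periodic, then for every $z$ the map $u\mapsto\pi u(z)$ is injective on $\mathcal E$.*

**Theorem 3 (Poincaré–Bendixson on the line).** *Let $g$ be periodic.*

*(a) Let $u$ solve (1) for $t\ge0$ with $|u|,|u_x|\le M$. Given $\varepsilon,L>0$, call $z$ exceptional if no $v\in\mathcal E$ satisfies $|\pi(u-v)|<\varepsilon$ on $z+[-L,L]^2$. The exceptional points in a square of side $R$ contained in $\{t>L\}$ have area $o(R^2)$, uniformly in $u$ and in the square.*

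*(b) Suppose $\Gamma$ contains a line. For every invariant measure, almost every $u$ is either invariant under that line or doubly periodic. In particular, if $g=g(x,u,u_x)$ is $1$-periodic in $x$, almost every $u$ is a steady state or a pulsating wave train:*
$$u(x,t+p)=u(x,t),\qquad u(x+n,t)=u(x,t-\tau)\qquad(p>0,\ n\in\mathbb N,\ \tau\in\mathbb R).$$

*(c) If $g=g(u,u_x)$ and $\Gamma=\mathbb R^2$, then $\mathcal E$ is the closure of the set of travelling waves $U(x-ct)\in\mathcal A$ with $U$ periodic or constant.*

An exceptional set in (a) is unavoidable, even for the Allen–Cahn equation [ER, P]. I do not know whether the exponent $3/2$ in Theorem 1 is optimal.

The difference of two solutions solves a linear equation
$$w_t=w_{xx}+b(x,t)w_x+c(x,t)w,\qquad \|b\|_\infty+\|c\|_\infty^{1/2}\le\kappa, \tag{2}$$
with measurable coefficients and $\kappa=\kappa(K)$. The proofs rest on the following inequality.

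**Theorem 4 (propagation of smallness).** *For every $A\ge1$ there are $C$ and $\theta\in(0,1)$, depending only on $A$, such that every solution of (2) on $\mathbb R\times(0,T]$ with $|w|\le1$ satisfies, for all $r>0$,*
$$\sup_{|x|\le Ar}|w(x,T)|\le e^{C(1+r^2/T+\kappa r)}\Big(\sup_{|x|\le r}|w(x,T)|\Big)^{\theta}.$$

The term $\kappa r$ is optimal, as exponentially decaying steady states show. For bounded measurable coefficients, Carleman estimates give $\|c\|^{2/3}+\|b\|^2$ in place of $\|c\|^{1/2}+\|b\|$. The exponent $2/3$ is optimal for systems in even dimensions [DZZ]. The improvements known to me require more regular or time-independent coefficients [ZZ, ABG]. Section 6 gives consequences for unique continuation and control.

**Method.** Theorem 4 is proved by total positivity. That real-valuedness can beat the Carleman exponent is familiar from the planar elliptic Landis problem [LMNN], where the method is different. Theorem 4 then shows that an exponentially accurate near-tangency of two solutions forces a true tangency nearby. Each tangency uses up a zero, and only $O(R)$ zeros are available to a square of side $R$.

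## 2. Tools

From now on we rescale time so that the second-order term is $\frac12\partial_x^2$. This only changes constants. We use interior parabolic estimates freely. On a time interval of length $\tau$ we write $H=\kappa^2\tau$.

**Diffusions.** From $(y,t)$ run backward in time the diffusion
$$dX_s=b(X_s,t-s)\,ds+dW_s,\qquad X_0=y,$$
with weight $Z_s=\exp\int_0^sc(X_\sigma,t-\sigma)\,d\sigma$. For a bounded solution $w$, the Itô–Krylov formula shows that $\mathcal M_s=Z_sw(X_s,t-s)$ is a continuous martingale. The solution with bounded data $f$ at time $t-\tau$ is
$$Pf(y)=\mathbb E[Z_\tau f(X_\tau)],\qquad\text{and } e^{-H}\le Z_s\le e^H\text{ for }s\le\tau.$$

**Change of drift.** Consider an event for $n$ independent such diffusions. Let $p$ be its probability, and $p_0$ its probability when $b=0$. By Girsanov's theorem and Hölder's inequality, for $0<\eta\le\frac12$,
$$p\le p_0^{1-\eta}e^{nH/(2\eta)},\qquad p_0\le p^{1-\eta}e^{nH/(2\eta)}. \tag{3}$$

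**The Karlin–McGregor formula** [KM]. Let $y_1<\dots<y_n$. Let $f_1,\dots,f_n\ge0$ be bounded and carried by disjoint intervals ordered from left to right. For independent diffusions $X^i$ starting at $y_i$,
$$\det\big(Pf_j(y_i)\big)=\mathbb E\Big[\prod_iZ^i_\tau f_i(X^i_\tau);\ \text{no two paths meet}\Big]. \tag{4}$$
The usual proof, which exchanges paths after their first meeting, preserves the product of the weights. If no $f_j$ vanishes almost everywhere, the determinant is positive. The $Pf_j$ then form a *Chebyshev system*: a nontrivial combination has at most $n-1$ zeros.

**Zeros** (Angenent [A]; Chen [C] for bounded drift; see [S2, §4]). A zero of $\pi w$ is called a *multiple zero* of $w$.

> **(Z)** Let $w\not\equiv0$ be a bounded solution on an open strip $\mathbb R\times I$. For every $t\in I$ the zeros of $w(\cdot,t)$ are isolated. If $(x_0,t_0)$ is a multiple zero, then for $t<t_0$ near $t_0$ the function $w(\cdot,t)$ has at least two simple zeros that tend to $x_0$ as $t\uparrow t_0$.

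A *thread* of $w$ is a continuous curve $x=\gamma(t)$ on which $w$ does not vanish.

**Lemma 1.** *Let $w$ be a continuous solution on $\mathbb R\times[t-\tau,t]$ with $|w|\le1$ and $|w(y,t)|\ge e^{-\Lambda}$. The diffusion from $(y,t)$ traces a thread with probability at least $e^{-\Lambda-H}$. There is a thread $\gamma$ over $[t-\tau,t]$ through $(y,t)$ along which*
$$|w|\ge\tfrac12e^{-\Lambda-H},\qquad|\gamma-y|\le\kappa\tau+\sqrt{2\tau(\Lambda+H+2)} .$$

*Proof.* Say $a=w(y,t)>0$. We have $|\mathcal M|\le e^H$. By optional stopping, $\mathcal M$ stays positive with probability at least $ae^{-H}$, and stays above $a/2$ with probability at least $\frac a2e^{-H}$. The displacement bound fails with probability at most $2e^{-\Lambda-H-2}$, which is smaller. ∎

Threads of opposite signs cannot meet. Hence the number of sign changes of $w(\cdot,t)$ is nonincreasing in $t$. The same holds for the number of sign changes between two given threads, since a thread that meets one of them can follow it from then on. By (Z), such a count, if finite, drops by at least one for each multiple zero.

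**Lemma 2.** *Let $|w|\le1$ on $\mathbb R\times[t-\tau,t]$. Suppose $w(\cdot,t)$ alternates in sign at $2m$ points of $[-D,D]$, with $|w|\ge e^{-\Lambda}$ at each. Put $q=D^2/\tau$. Then*
$$m\log\frac m{eq}\le8\Lambda+16H+2q+2 .$$
*In particular $m\le C(1+\Lambda+H+q)$.*

*Proof.* Rescale so that $\tau=1$. Start independent diffusions at the $n=2m$ points $y_i$. If all of them trace threads, no two meet. By Lemma 1 and (3) with $\eta=\frac12$, the probability $p_0$ that Brownian motions from the $y_i$ do not meet satisfies
$$p_0^2\ge e^{-4n\Lambda-8nH}.$$

By the Karlin–McGregor formula, $p_0=\frac1{n!}\mathbb E\,|\det(e^{\xi_jy_i-y_i^2/2})|$, with $\xi_j$ independent standard Gaussians. The Cauchy–Schwarz inequality and the Cauchy–Binet formula give
$$p_0^2\le\det(e^{y_iy_k})/n!.$$

By Taylor's formula, $(e^{y_iy_k})$ differs from a matrix of rank at most $m$ by entries of size at most $e^q(eq/m)^m$. So its first $m$ singular values are at most $ne^q$, and the others are at most $ne^q(eq/m)^m$. Since $n^n\le e^nn!$, we get
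$$p_0^2\le e^{n(1+q)}(eq/m)^{m^2}.$$
Compare the two bounds. ∎

We write $[f]_\delta=\operatorname{sign}(f)(|f|-\delta)_+$. Lemma 2 bounds the number of sign changes of $[w(\cdot,t)]_{e^{-\Lambda}}$ in $[-D,D]$.

## 3. Proof of Theorem 4

The key step is a Remez-type inequality for data with few sign changes.

**Lemma 3.** *Let $\tau=1$. Let $N$ be an integer with $1+\kappa^2\le N\le D^2$, and put $a=\sqrt N$. Let $f$ be bounded and piecewise continuous, zero on $(-\infty,-D)$, with fewer than $N$ sign changes. Then, with an absolute constant $C$,*
$$\sup_{[-a,0]}|Pf|\le e^{CDa}\sup_{[0,a]}|Pf| .$$

*Proof.* We may assume $f=\sum_{j=1}^n(-1)^jf_j$, where $1\le n\le N$ and the $f_j$ are nonzero and as in (4). Put
$$F=Pf,\qquad F_j=Pf_j,\qquad V=\operatorname{span}(F_j),\qquad J=[0,a].$$
Write $\|\cdot\|$ for the supremum norm on $J$. The Chebyshev property gives $\|F\|>0$. Fix $y\in[-a,0)$ with $F(y)\ne0$, and let $\Theta=|F(y)|/\|F\|$.

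*Step 1. If $G=P1_I$ for an interval $I$ to the left of $-D$, then*
$$d:=\operatorname{dist}_{C(J)}(G,V)\le G(y)/\Theta. \tag{5}$$

Both $(F_1,\dots,F_n)$ and $(G,F_1,\dots,F_n)$ are Chebyshev systems. Let $\varphi$ be $G$ minus its best approximation on $J$ from $V$. By Chebyshev's alternation theorem, $\varphi$ takes the values $\pm d\neq0$ alternately at $n+1$ points of $J$. In particular it has zeros $\zeta_1<\dots<\zeta_n$ in $J$.

Put $\lambda=\varphi(y)/F(y)$. If $|\lambda|\,\|F\|<d$, then $\varphi-\lambda F$ has $n$ zeros in $J$ and another at $y$, which is impossible. Hence $d\,\Theta\le|\varphi(y)|$.

By Cramer's rule, $\varphi(y)$ is the determinant of $(G,F_1,\dots,F_n)$ at $(y,\zeta_1,\dots,\zeta_n)$, divided by that of $(F_1,\dots,F_n)$ at $(\zeta_1,\dots,\zeta_n)$. Write both by (4). In the numerator, drop the requirement that the first path avoid the others. This gives $0\le\varphi(y)\le G(y)$ and proves (5).

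*Step 2. Many such functions $G$ are quantitatively independent on $J$.*

Let $h=1/(2a)$ and $y_i=ih\in J$ for $1\le i\le2N$. Let $I_k$ be the interval of length $h$ centred at $y_k-D-2a$. It lies to the left of $-D$. Put $G_k=P1_{I_k}$.

Recall that $\kappa\le a\le D$. A diffusion from $x\ge-a$ can end in $I_k$ only if $W_1\le-(D-2a)$. Therefore
$$G_k(x)\le U:=e^{-D^2/2+3Da}\qquad(x\ge-a). \tag{6}$$

Consider the open tube of half-width $h/2$ around the straight path from $y_i$ to the centre of $I_i$. These tubes are disjoint. By the Cameron–Martin formula and the small-ball estimate, Brownian motion from $y_i$ stays in its tube with probability at least
$$\exp\big(-\tfrac12(D+2a)^2-\tfrac12(D+2a)h-C/h^2\big)\ge e^{-D^2/2-CDa}.$$
By (3) with $n=1$ and $\eta=a/(2D)$, the same bound holds for the diffusion, with a larger $C$. So (4) gives
$$\det\big(G_k(y_i)\big)\ge\big(e^{-D^2/2-CDa}\big)^{2N}.$$

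*Step 3.* By (5) and (6), the matrix $(G_k(y_i))$ differs from a matrix of rank at most $N$ by entries of size at most $U/\Theta$. Its first $N$ singular values are at most $2NU$, and the others are at most $2NU/\Theta$. So its determinant is at most $(2NU)^{2N}\Theta^{-N}$. Comparing with Step 2,
$$\Theta\le(2Ne^{CDa})^2\le e^{C'Da}.\qquad∎$$

**Proof of Theorem 4.** We claim that there are absolute constants $\sigma,C_0>0$ such that, whenever $\Lambda\ge C_0(1+r^2/T+\kappa r)$,
$$|w(\cdot,T)|\le e^{-\Lambda}\text{ on }[0,r]\quad\Longrightarrow\quad|w(\cdot,T)|\le e^{-\Lambda/2}\text{ on }[-\sigma r,0]. \tag{7}$$

We choose $\varepsilon$ small, then $\alpha$ small, then $C_0$ large. Parabolic scaling preserves $r^2/T$ and $\kappa r$, so we may assume $r^2=\Lambda/\alpha$. Then $T\ge C_0/\alpha>1+1/\alpha$ and $\kappa^2\le\alpha\Lambda/C_0^2$. For large $C_0$ we also have $1+\kappa^2\le\varepsilon^2\Lambda$. Put
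$$D=4\sqrt\Lambda,\qquad N=\lceil\varepsilon^2\Lambda\rceil,\qquad f=1_{[-D,D]}\,[w(\cdot,T-1)]_{e^{-\Lambda}} .$$

Lemma 2 at time $T-1$, with $\tau=1/\alpha$, reads
$$m\log\frac m{16e\alpha\Lambda}\le60\Lambda .$$
If $\alpha$ is small in terms of $\varepsilon$, this forces $m<\varepsilon^2\Lambda/4$. So $f$ has fewer than $N$ sign changes.

Let $P$ be the evolution from $T-1$ to $T$. For $|y|\le\sqrt\Lambda$,
$$|w(y,T)-Pf(y)|\le e^{\kappa^2}\big(e^{-\Lambda}+\mathbb P(|W_1|>2\sqrt\Lambda)\big)\le3e^{-(1-\varepsilon^2)\Lambda}.$$
Since $\sqrt N\le2\varepsilon\sqrt\Lambda\le\sqrt\Lambda\le r$, Lemma 3 gives
$$|w(\cdot,T)|\le7e^{C\varepsilon\Lambda-(1-\varepsilon^2)\Lambda}\le e^{-\Lambda/2}\quad\text{on }[-\sqrt N,0].$$
This proves (7) with $\sigma=\varepsilon\sqrt\alpha$.

Now let $k=\lceil A/\sigma\rceil$ and $\theta=2^{-k}$, and suppose $|w(\cdot,T)|\le e^{-\Lambda}$ on $[-r,r]$. If $\theta\Lambda\ge C_0(1+r^2/T+\kappa r)$, apply translates and reflections of (7) $k$ times on each side. This gives $|w(\cdot,T)|\le e^{-\theta\Lambda}$ on $[-Ar,Ar]$. Otherwise the asserted inequality holds with $C=C_0$, because $|w|\le1$. ∎

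## 4. Near-tangencies are rare

First we show that a nodal domain of tiny amplitude splits a solution into two nearly decoupled parts.

**Lemma 4.** *Let $v$ be a bounded continuous solution on $\mathbb R\times[t-\tau,t]$ with $v(y,t)\ne0$. Suppose every thread through $(y,t)$ has $|v|\le\delta$ at time $t-\tau$. Then $v=v_-+v_+$, where $v_\pm$ are solutions bounded by $e^H\sup|v|$, and*
$$|v_-(\cdot,t)|\le e^H\delta\ \text{ on }[y,\infty),\qquad|v_+(\cdot,t)|\le e^H\delta\ \text{ on }(-\infty,y].$$

*Proof.* Say $v(y,t)>0$, and fix a thread $\gamma$ through $(y,t)$. Let $v_-$ and $v_+$ have as initial data the parts of $v(\cdot,t-\tau)$ to the left and to the right of $\gamma(t-\tau)$. By symmetry it suffices to bound $v_-(x,t)$ for $x\ge y$.

Run the diffusion from $(x,t)$, and let $\mathcal M$ be the martingale of $v$. Let $\rho_1$ be its first meeting with $\gamma$. Let $\sigma_k$ be the first zero of $\mathcal M$ after $\rho_k$, and $\rho_{k+1}$ the first meeting with $\gamma$ after $\sigma_k$. A time that does not occur in $[0,\tau]$ is set to $\infty$. By continuity only finitely many occur.

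The event $\{\rho_1<\infty\}$ splits into three parts:

- $E_0$, where the last finite time is some $\rho_k$;
- $E_-$, where it is some $\sigma_k$ and the path is then to the left of $\gamma$;
- $E_+$, where it is some $\sigma_k$ and the path is then to the right of $\gamma$.

On $E_0$, following $\gamma$ until the last $\rho_k$ and the path afterwards gives a thread through $(y,t)$. So $0<\mathcal M_\tau\le e^H\delta$ on $E_0$.

Let $L_k$ be the event that $\sigma_k<\infty$ and the path is then to the left of $\gamma$. Since $v>0$ on $\gamma$, optional stopping gives
$$0=\mathbb E[\mathcal M_{\rho_{k+1}\wedge\tau};L_k]\ge\mathbb E[\mathcal M_\tau;L_k,\ \rho_{k+1}=\infty].$$
Summing over $k$ gives $\mathbb E[\mathcal M_\tau;E_-]\le0$. Likewise $\mathbb E[\mathcal M_\tau;E_+]\le0$. On the other hand,
$$\mathbb E[\mathcal M_\tau;\rho_1<\infty]=\mathbb E[\mathcal M_{\rho_1};\rho_1<\infty]\ge0 .$$
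Hence $-e^H\delta\le\mathbb E[\mathcal M_\tau;E_-]\le0$.

Finally, a path from $x\ge y$ that ends to the left of $\gamma$ has met $\gamma$. So
$$v_-(x,t)=\mathbb E[\mathcal M_\tau;E_-]+\mathbb E[\mathcal M_\tau;E_0,\ X_\tau<\gamma(t-\tau)],$$
and the last term lies in $[0,e^H\delta]$. ∎

Theorem 4 forbids such a splitting near a point where the solution is not small. So nodal domains that survive for a while cannot be tiny.

**Lemma 5.** *Given $\kappa$ and $A\ge1$, there are $\beta\in(0,\frac13)$ and $B$ with the following property. Let $\ell\ge1$, $T=\beta\ell$ and $\delta=e^{-B\ell}$. Let $w$ be a solution on $\mathbb R\times[-2\ell,0]$ with $|w|\le1$, and suppose $|w(y,0)|\ge e^{-A\ell}$ for some $|y|\le A\ell$.*

*(i) There are threads $\gamma_\pm$ of $w$ over $[-3T,0]$ with $\ell\le\pm\gamma_\pm\le4\ell$, along which $|w|>2\delta$.*

*(ii) Let $v$ be a continuous solution of the same equation on $\mathbb R\times[-3T,0]$ with $|v-w|\le\delta$, and let $t\in[-2T,0]$. If $v(\cdot,t)$ alternates in sign at $n$ points between $\gamma_-$ and $\gamma_+$, then $v(\cdot,t-T)$ alternates in sign at $n$ points between $\gamma_-$ and $\gamma_+$ at which $|v|>\delta$.*

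*Proof.* The constants $C_i$ depend only on $\kappa$ and $A$. By Lemma 1, for each $t\in[-\ell,0]$ there is $|x|\le C_1\ell$ with $|w(x,t)|\ge e^{-C_1\ell}$. Theorem 4, with radius $\ell/2$ and duration $\ell$, then gives
$$\sup_J|w(\cdot,t)|\ge e^{-C_2\ell} \tag{8}$$
for all $t\in[-\ell,0]$ and all intervals $J\subset[-5\ell,5\ell]$ of length $\ell$.

Choose points of $\pm[2\ell,3\ell]$ at which $|w(\cdot,0)|\ge e^{-C_2\ell}$, and apply Lemma 1 with $\tau=3\beta\ell$. For small $\beta$ the threads move by at most $\ell$, and $|w|\ge e^{-C_3\ell}$ on them. Fix such a $\beta$. Then (i) holds for large $B$.

For (ii), let $x$ be one of the $n$ points. Suppose every thread of $v$ through $(x,t)$ has $|v|\le\delta$ at time $t-T$. Split $v=v_-+v_+$ by Lemma 4. Then $|v_+(\cdot,t)|\le e^{\kappa^2T}\delta$ on $[x-\ell,x]$. Theorem 4, with radius $\ell/2$ and duration $\beta\ell$, gives $|v_+(\cdot,t)|\le e^{C_4\ell}\delta^\theta$ on $[x,x+\ell]$. On that interval, therefore,
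$$|w(\cdot,t)|\le\delta+e^{\kappa^2T}\delta+e^{C_4\ell}\delta^\theta .$$
For large $B$ this contradicts (8).

So each of the $n$ points has a thread of $v$ with $|v|>\delta$ at time $t-T$. If it meets $\gamma_+$ or $\gamma_-$, let it follow that curve from the first meeting on; there too $|v|>\delta$. Neighbouring threads have opposite signs, so their endpoints keep their order. ∎

Let $Q_\ell=[0,\ell]\times[\ell,2\ell]$.

**Proposition 6 (a near-tangency forces a tangency).** *Given $\kappa$ and $A\ge1$, there is $B$ with the following property. Let $\ell\ge1$, and let $w$ be a solution on $\mathbb R\times[-2\ell,2\ell]$ with*
$$|w|\le1,\qquad\sup_{Q_\ell}|w|\ge e^{-A\ell},\qquad|\pi w(0,0)|\le e^{-B\ell}.$$
*Then $w$ has a multiple zero in $[-4\ell,4\ell]\times[-\ell,\ell]$.*

*Proof.* We first construct a solution $\psi$ on $\mathbb R\times(-2\ell,2\ell]$ with
$$\pi\psi(0,0)=\pi w(0,0),\qquad|\psi|\le e^{C\ell}|\pi w(0,0)|. \tag{9}$$

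Let $\psi_1,\psi_2$ have data $1_{x<0}$ and $1_{x>0}$ at time $-2\ell$. Run independent diffusions $X^1,X^2$ from $(0,0)$ and $(h,0)$, where $0<h\le1$, for time $\tau=2\ell$. Then
$$X^2_s-X^1_s\ge Y_s:=h+W^2_s-W^1_s-2\kappa s .$$
Consider the event that $Y$ stays positive, $Y_\tau>2\kappa\tau+2$, and $|W^1_\tau+W^2_\tau|\le1$. On it the paths do not meet, and $X^1_\tau<0<X^2_\tau$. The process $W^1+W^2$ is independent of $Y$. By the reflection formula for Brownian motion with constant drift, the event has probability at least $he^{-C\ell}$.

Apply (4), divide by $h$, and let $h\to0$. The Wronskian of $\psi_1,\psi_2$ at the origin is at least $e^{-C\ell}$. Also $|\psi_i|\le e^{C\ell}$ and $|\pi\psi_i(0,0)|\le e^{C\ell}$. So a linear combination of $\psi_1$ and $\psi_2$ satisfies (9).

By Lemma 1 there is $A'=A'(\kappa,A)$ such that, for every $t\in[0,\ell]$, some $|y|\le A'\ell$ has $|w(y,t)|\ge e^{-A'\ell}$. Let $T$ and $\delta$ be given by Lemma 5 for $A'$. Apply that lemma with final time $T$ in place of $0$. It gives threads $\gamma_\pm$ over $[-2T,T]$.

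For large $B$ we have $|\psi|\le\delta$. The solution $v=w-\psi$ has a multiple zero at the origin, and $\gamma_\pm$ are threads of $v$. Let $S_w(t)$ and $S_v(t)$ count sign changes between $\gamma_-$ and $\gamma_+$; they are finite by (Z). Then
$$S_w(-2T)\ge S_v(-T)>S_v(0)\ge S_w(T).$$
The outer inequalities follow from Lemma 5(ii), applied to $v$ and to $w$ respectively, together with $|v-w|\le\delta$. The middle one is the drop at the multiple zero of $v$.

If $w$ had only simple zeros between $\gamma_-$ and $\gamma_+$, then $S_w$ would be constant. ∎

**Proposition 7.** *Given $\kappa$ and $A\ge1$, there is $B$ with the following property. Let $w$ be a solution on $\mathbb R^2$ with $|w|\le1$. Let $\ell\ge1$ and $R\ge B\ell$. Call $z$ **$\ell$-critical** if*
$$\sup_{z+Q_\ell}|w|>e^{-A\ell}\quad\text{and}\quad|\pi w(z)|<e^{-B\ell}.$$
*Then a set of $\ell$-critical points in $[-R,R]^2$ with mutual distances at least $\ell$ has at most $C(\kappa)R$ elements.*

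*Proof.* We approximate $w$ by a solution with only $O(R)$ sign changes on the whole line.

Let $\chi(x)=(1+e^{-3R}\cosh x)^{-1}$. Then $|\chi'|\le\chi$ and $|\chi''|\le3\chi$. So $\tilde w=\chi w$ solves an equation of type (2) with a constant $\kappa'$ depending only on $\kappa$.

Put $\delta=e^{-(4\kappa'^2+1)R}$ and $f=[\tilde w(\cdot,-2R)]_\delta$. This function is continuous and supported in $|x|\le CR$. By Lemma 2 with $\tau=R$, it has at most $CR$ sign changes. Let $v$ solve the equation of $\tilde w$ with data $f$ at time $-2R$. Then $|v-\tilde w|\le e^{-R}$ for $|t|\le2R$. Hence $|v|\le2$ on this strip, and
$$|v-w|\le2e^{-R}\ \text{ on }[-2R,2R]^2,\qquad|\pi(v-w)|\le Ce^{-R}\ \text{ on }[-R,R]^2 .$$

Take $B$ large compared with $A$ and with the constant of Proposition 6 for $\kappa'$ and $A+2$. Since $e^{-R}\le e^{-B\ell}$, that proposition applies to $v/2$ at each $\ell$-critical point of $w$ in $[-R,R]^2$. So, if there is such a point, $v\not\equiv0$, and $v$ has a multiple zero within distance $5\ell$ of each of them.

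One multiple zero serves at most $121$ of the given points. Since $f$ has at most $CR$ sign changes, $v$ has at most $CR$ multiple zeros. ∎

## 5. Proofs of Theorems 1–3

For $u,v\in\mathcal A$ we apply the preceding results to $w=(u-v)/(2M)$.

### Proof of Theorem 1

Let $B$ and $C_1\ge1$ be the constants of Proposition 7 for $A=1$. Let $\ell_*\ge1$ be a power of two with $2Me^{-\ell_*}\le\varepsilon/2$. It suffices to treat $R=4^k$ with $\sqrt R\ge\max(B,\ell_*)$. Indeed, $N_\varepsilon$ is monotone, and bounded values of $R$ are covered by equicontinuity.

Each dyadic subsquare of $[0,R]^2$ of side $\ell\le\sqrt R$ has the form $z+Q_\ell$ with $z\in[-R,R]^2$. Call $z$ its *probe*.

A *cell of scale $\ell$* is a subset of $\mathcal A$ together with a list of at most $4C_1R$ dyadic squares of side $\ell$. We require that any two members of the subset differ by at most $\varepsilon$ at all points of $[0,R]^2$ outside the listed squares. The set $\mathcal A$, with all $R$ squares listed, is a cell of scale $\sqrt R$.

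We claim that a cell of scale $\ell\in[\ell_*,\sqrt R]$ splits into at most $e^{CR\ell}$ cells of scale $\ell/2$.

1. Record $\pi u$ at the probes of the listed squares, so finely that two solutions with the same record differ there by less than $2Me^{-B\ell}$. This gives at most $e^{CR\ell}$ classes.
2. Fix a member $u_*$ of each class. For $u$ in that class, mark the listed squares on which $\sup|u-u_*|>\varepsilon/2$. Their probes are $\ell$-critical for $(u-u_*)/(2M)$. By Proposition 7, at most $C_1R$ squares are marked.
3. Split each class according to the set of marked squares. This gives at most $2^{4C_1R}$ parts. Two members of one part differ by at most $\varepsilon$ on each unmarked square. Listing the four quarters of each marked square makes the part a cell of scale $\ell/2$.

This proves the claim. The scales form a geometric sequence, so $\mathcal A$ splits into at most $e^{2CR^{3/2}}$ cells of scale $\ell_*/2$. By equicontinuity on the at most $4C_1R$ listed squares, each of these cells splits into at most $e^{C(K,M,\varepsilon)R}$ sets of diameter at most $\varepsilon$. ∎

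### Proof of Theorem 2

(a) Take $t=0$. By (Z), $w(y,0)\ne0$ for some $y$. For large $\ell$ we have $|y|\le\ell$ and $|w(y,s)|\ge e^{-\ell}$ for all $s$ near $0$. Apply Lemma 5 with $A=1$, final time $s$, and $w$ itself in part (ii).

If $w(\cdot,s)$ alternates at $n$ points of $[-\ell,\ell]$, then $w(\cdot,s-\beta\ell)$ alternates at $n$ points of $[-4\ell,4\ell]$ with $|w|>e^{-B\ell}$. Lemma 2 with $\tau=\ell$ gives $n\le C\ell$. By (Z), every zero at time $0$ has a sign change nearby at slightly earlier times. This proves (a).

(b) Suppose that $u\ne v$ lie in $\mathcal E$ and $\pi u(z)=\pi v(z)$. Averaging two measures, we find an invariant $\mu$ whose support contains both. By (Z) there is $A\ge1$ with $\sup_{z+Q_1}|w|>e^{-A}$.

Let $O\subset\mathcal A^2$ be the set of pairs for whose normalized difference $z$ is $1$-critical, with this $A$. It is open and contains $(u,v)$, so $(\mu\times\mu)(O)>0$.

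Choose a lattice $\Gamma_0\subset\Gamma$ whose points are at least $1$ apart. By invariance, the expected number of $1$-critical points in $(z+\Gamma_0)\cap[-R,R]^2$ is at least $cR^2(\mu\times\mu)(O)$ for large $R$. By Proposition 7 it is at most $CR$. This is a contradiction. ∎

### Proof of Theorem 3

(a) Suppose the assertion fails for solutions $u_k$ and squares $S_k$ whose sides tend to infinity. Every point is within bounded distance of $\Gamma$, and $\mathcal E$ is $\Gamma$-invariant. So there is $L'$ such that, for a fixed positive proportion of the $\gamma\in\Gamma\cap S_k$ in Haar measure, the translate $u_k(\cdot+\gamma)$ has distance at least $\varepsilon$ from $\mathcal E$ on $[-L',L']^2$.

Redefine $u_k(\cdot,t)=u_k(\cdot,1)$ for $t<1$. This affects a vanishing proportion of the windows and places all translates in one compact set. The distributions of the translates have a weak limit point. It is $\Gamma$-invariant and carried by $\mathcal A$. It gives positive mass to a closed set disjoint from $\mathcal E$, contradicting the definition of $\mathcal E$.

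(b) Let $\mathbb Re\subset\Gamma$, and let $e'\in\Gamma$ be independent of $e$. Write
$$\phi_su=u(\cdot+se),\qquad\Psi u=u(\cdot+e').$$
By Poincaré's recurrence theorem, almost every $u$ lies in $\mathcal E$ and is recurrent under $\phi$ and under every power $\Psi^n$. Fix such a $u$, and assume $\partial_eu\not\equiv0$.

*Step 1: a planar vector field.* For $v\in\mathcal A$, the quotients $(\phi_hv-v)/h$ are uniformly bounded in $L^q$ on unit squares. They solve equations (2) with a common $\kappa$. By interior estimates they are uniformly bounded in $W^{2,1}_q$ on unit squares, for every $q<\infty$.

So they converge to $\partial_ev$ locally uniformly together with their $x$-derivatives. The limit solves an equation (2), and by compactness $\xi(v):=\pi\partial_ev(0)$ is continuous on $\mathcal A$. The curve $\zeta(s)=\pi u(se)$ is $C^1$, with $\zeta'(s)=\xi(\phi_su)$.

We claim that $\xi(u)\ne0$. By (Z), $\partial_eu$ does not vanish identically on $Q_1$. If $\xi(u)=0$, then Proposition 6 with $\ell=1$ applies to a fixed multiple of $(\phi_hu-u)/h$ for all small $h$. So $\phi_hu-u\not\equiv0$ has a multiple zero, contradicting Theorem 2(b).

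*Step 2: $u$ is periodic under $\phi$.* This is the classical Poincaré–Bendixson argument, used as in [FM]. By Theorem 2(b), $v\mapsto\pi v(0)$ is a homeomorphism of $\mathcal E$ onto its image. So there is a short open segment through $\zeta(0)$ that $\zeta$ can cross only transversally and in one direction. By recurrence, $\zeta$ crosses it at arbitrarily late times, at points tending to $\zeta(0)$.

If $u$ were not periodic, $\zeta$ would be injective. By the Jordan curve theorem, its successive crossings would then move monotonically away from $\zeta(0)$. Hence $u$ has a least period $p>0$ under $\phi$.

*Step 3: a second period.* By Theorem 2(b), for each $r\in\mathbb R$ the set
$$J_r=\{\pi u(re'+se):0\le s\le p\}$$
is a Jordan curve. Suppose that no $\Psi^nu$ with $n\ge1$ lies on the $\phi$-orbit of $u$. Then, by the same theorem, $J_r\cap J_{r+n}=\emptyset$ for all $r\in\mathbb R$ and $n\ge1$.

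By recurrence, a sequence of the parametrized loops $J_n$ converges uniformly to $J_0$. So for some $n\ge1$ the curves $J_0$ and $J_n$ wind around a common point. Being disjoint, they are strictly nested. By continuity of winding numbers, $J_r$ and $J_{r+n}$ are nested in the same way for all $r$.

Therefore $\max_s(\Psi^{jn}u)(se)$ is strictly monotone in $j$. This contradicts recurrence under $\Psi^n$. Hence $\Psi^nu=\phi_su$ for some $n\ge1$ and some $s$, and $u$ is doubly periodic.

(c) Apply (b) to both coordinate axes. Almost every $u$ is doubly periodic, possibly constant. If its group of periods were discrete, its orbit would be a two-dimensional torus in $\mathcal E$. This is impossible, since $\mathcal E$ embeds in the plane.

So the group of periods contains a line. If this line is the $x$-axis, then $u$ is a periodic solution of a scalar autonomous ODE, hence constant. Otherwise $u=U(x-ct)$ with $U$ periodic. Conversely, the orbit of each such wave is the support of an invariant measure, and $\mathcal E$ is closed. ∎

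## 6. Further consequences of Theorem 4

**Corollary 8 (parabolic Landis theorem).** *There is an absolute constant $C_*$ with the following property. If $w$ is a bounded solution of (2) on $\mathbb R\times(-\infty,0]$ and $|w(x,0)|\le e^{-\lambda x}$ for all large $x$, with $\lambda>C_*\kappa$, then $w\equiv0$.*

*Proof.* Apply Theorem 4 to the interval $[r,3r]$ with $A=3$, and let the duration tend to infinity. On $[-r,r]$ this gives $|w(\cdot,0)|\le C_we^{(C\kappa-\theta\lambda)r}$. Let $r\to\infty$ and use backward uniqueness, which is contained in (Z). ∎

**Corollary 9.** *Let $\omega\subset(0,1)$ be a nonempty open interval.*

*(a) Solutions of (2) on $(0,1)\times(0,T]$ with zero Dirichlet data satisfy*
$$\|w(\cdot,T)\|_\infty\le e^{C_\omega(1+1/T+\kappa^2T)}\int_0^T\!\!\int_\omega|w| .$$

*(b) Let $f\in C^1(\mathbb R)$ satisfy $f(0)=0$ and $f(s)=o(|s|\log^2|s|)$ as $|s|\to\infty$. For every $T>0$ and every bounded initial state $y_0$, some bounded control $h$ steers the Dirichlet problem $y_t=y_{xx}+f(y)+h1_\omega$ to zero at time $T$.*

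Fernández-Cara and Zuazua [FZ] proved (a), for $b=0$, with an additional term $\|c\|_\infty^{2/3}$ in the exponent. They obtained (b) with $\log^{3/2}$ in place of $\log^2$, and showed that it can fail for growth $|s|\log^p|s|$ with any $p>2$. So (b) identifies the critical exponent in one dimension.

*Proof.* (a) Extend $w$ to an odd $2$-periodic solution on the line. Let $\omega'$ be the middle half of $\omega$, and let $O$ be the supremum of $|w|$ on $\omega'\times[T/2,T]$. Take $A$ and $\theta$ in Theorem 4 so that the $A$-fold dilate of $\omega'$ covers $[0,1]$.

Fix $\lambda\in(1-\theta,1)$, and put $t_k=T(1+\lambda^k)/2$ and $a_k=\|w(\cdot,t_k)\|_\infty$. Since $2\kappa\le1/T+\kappa^2T$, Theorem 4 on $[t_{k+1},t_k]$ gives
$$a_k\le e^{C(1+\lambda^{-k}/T+\kappa^2T)}\,O^\theta a_{k+1}^{1-\theta}.$$
The $a_k$ are bounded and $\sum_k((1-\theta)/\lambda)^k<\infty$. Iterating gives $a_0\le e^{C(1+1/T+\kappa^2T)}O$.

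The local maximum estimate on parabolic cylinders of radius comparable to $\rho=\min(1,\sqrt T,1/\kappa)$ gives $O\le C\rho^{-3}\int_0^T\!\int_\omega|w|$. The factor $\rho^{-3}$ is absorbed in the exponential.

(b) We use the fixed-point argument of [FZ]. For large $m$ put
$$\kappa=1+\sup_{|s|\le m}|f(s)/s|^{1/2}=o(\log m),\qquad T'=\min(T,1/\kappa).$$
Let $|\bar y|\le m$ on $(0,1)\times(0,T')$. By (a) and duality, the linear equation with potential $f(\bar y)/\bar y$ has a control steering $y_0$ to zero at time $T'$, with
$$\|h\|_\infty\le e^{C(1/T+\kappa)}\|y_0\|_\infty .$$
Every such control gives a state with $|y|\le e^{C'(1/T+\kappa)}\|y_0\|_\infty$. This is at most $m$ once $m$ is large.

Assign to $\bar y$ the set of these states. In the $L^2$ topology this map has nonempty convex values, a closed graph and relatively compact range. Kakutani's theorem gives a fixed point. Take $h=0$ after time $T'$. ∎
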